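# Expander entropy and the volume of immortal Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov and Besson–Courtois–Gallot bounded the volume of a closed manifold from below by its topology, given a lower bound on the Ricci curvature. Using the expander entropy of Feldman–Ilmanen–Ni, we prove these bounds for the asymptotic volume of every immortal Ricci flow, with no assumption on curvature or collapsing. The constant is sharp for hyperbolic manifolds. In particular, Schoen's volume conjecture holds for every metric whose Ricci flow is immortal.

In dimension four we settle the conjecture of Fang–Zhang–Zhang that a long-time normalized flow with bounded scalar curvature forces a Gromov–Hitchin–Thorpe inequality. We also show that every non-singular solution on a closed hyperbolic four-manifold converges to the hyperbolic metric. Applied to a fixed metric, the same calculation shows that hyperbolic metrics minimize the $L^{n/2}$ norm of the negative part of the Ricci curvature.

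---

A topologically large manifold with $Rc\ge-(n-1)g$ must have large volume. Gromov [G1] bounded the volume from below by the simplicial volume $\|M\|$. When $M$ maps with degree $d$ to a closed hyperbolic manifold $X$, Besson, Courtois and Gallot [BCG2] proved the sharp bound $\operatorname{vol}M\ge|d|\operatorname{vol}X$. Schoen [S] conjectured that for $M=X$ it is enough to assume $R\ge-n(n-1)$. This is known near the hyperbolic metric [BCG1]. It is also known in dimension three, where the Ricci flow finds the hyperbolic pieces [P2, AST].

In higher dimensions, limits of immortal flows have been identified only under additional hypotheses (see [L, BL]). It is therefore not clear that the obstructions to Einstein metrics also obstruct long-time solutions. Fang, Zhang and Zhang [FZZ] conjectured that they do in dimension four. If $\|M\|\neq0$, Perelman's invariant of $M$ is negative, and the normalized flow exists for all time with bounded scalar curvature, then one should have
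$$2\chi(M)-3|\tau(M)|\ge\frac{1}{1295\pi^2}\|M\|.$$
See also [BI]. The inequality with right-hand side zero is proved in [FZZ, ZZ], and the Einstein case is due to Gromov and Kotschick [G1, Ko]. As far as we know, the conjecture has remained open.

In this note we obtain such bounds without finding a limit. In §1 we solve the heat equation on the universal cover and estimate the Fisher information of the solution. The usual parabolic gradient estimate involves the constant $n$, whereas the sharp bound needs the $n-1$ of Yau's estimate for harmonic functions. The expander entropy $\mathcal W_+$ of [FIN] closes this gap. It stays monotone after we subtract a term measuring how far the solution is from being harmonic. Since $\mathcal W_+$ is controlled by the volume, that term must decay.

In §2 we draw the consequences. These are the sharp volume bound, its equality case for type III flows, and the conjecture of [FZZ], with $17$ in place of $1295$ and no hypothesis on Perelman's invariant.

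Several ingredients are borrowed. Lemma 1.2 is a form of Bamler's gradient estimate [Ba, §4], and the Hessian inequality (1.9) is Yau's [Y]. Integrating such inequalities against heat kernels on a cover goes back to Kaimanovich [Ka] and Ledrappier–Wang [LW]. Proposition 2.1 is due in substance to [G1, BCG2]. The new steps are Theorem 1.3 and Proposition 1.4.

We do not prove Schoen's conjecture in full, because the argument stops at the first singular time. Gromov's related conjecture [G2], which bounds $\|M\|$ using scalar curvature alone, leaves the constant unspecified and so does not contain the sharp statements below.

## §1 Fisher information and the expander entropy

Throughout, $M$ is closed, connected and oriented, of dimension $n\ge3$, with universal cover $\tilde M$ and deck group $\Gamma$. A *kernel* is a smooth function $K>0$ on $\tilde M$ such that $\log K$ has bounded derivatives of every positive order and
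$$\sum_{\gamma\in\Gamma}K_\gamma=1,\qquad K_\gamma:=K\circ\gamma^{-1}.$$
To construct one, take $e^{-ar}$, with $r$ a smoothed distance function and $a$ large, and divide by the sum of its translates.

The *Fisher information* of $K$ and its trace are
$$I:=\sum_\gamma\frac{dK_\gamma\otimes dK_\gamma}{K_\gamma},\qquad E:=\operatorname{tr}_gI .$$
Both descend to $M$. Write $q:=\nabla\log K$ and $y:=|q|^2$. Then $E(x)$ is the mean of $y$ over the fibre above $x$, with weights $K$. For a smooth measure $m$ and a symmetric tensor $B$ on $M$,
$$\int_{\tilde M}K\,B(q,q)\,dm=\int_M\langle B,I\rangle\,dm. \tag{1.1}$$
From now on, integrals containing the factor $K$ are over $\tilde M$ and all others are over $M$. Each integrand on $\tilde M$ will be the integrable function $K$ times a bounded function, which justifies integration by parts.

Define
$$\Sigma(M):=\inf_{g,K}\int\left(\frac{E}{(n-1)^2}\right)^{n/2}dv .$$
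This is a version of the spherical volume of [BCG1]. We bound it from below in §2.

Now let $g(t)$, $t\ge0$, solve $\partial_tg=-2Rc$. Since $R\ge-n/2t$, the scaled volume
$$V(t):=\frac{\operatorname{vol}(g(t))}{(2(n-1)t)^{n/2}}$$
is nonincreasing [H; FIN, (1.7)]. If the flow is immortal, let $V_\infty$ be its limit. For the flow starting from a hyperbolic metric, $V_\infty$ is the hyperbolic volume.

**Theorem 1.1 (Volume bound).** *For each $\varepsilon>0$ there is $T=T(n,\varepsilon)$ such that every Ricci flow on $M\times[0,Tt_0]$, $t_0>0$, satisfies*
$$\Sigma(M)\le(1+\varepsilon)V(t_0).$$
*In particular, every immortal flow satisfies $\Sigma(M)\le V_\infty$.*

The proof is given after Proposition 1.4. Fix a kernel $K_0$ and solve $\partial_tK=\Delta K$ on $(\tilde M,g(t))$ with initial value $K_0$. To do so, note that $K/K_0$ must solve a linear parabolic equation with initial value $1$, whose coefficients are bounded together with all derivatives. Its bounded solution has a positive lower bound and bounded derivatives on compact time intervals. The sum $\sum K_\gamma$ solves the heat equation on $M$, so it remains equal to $1$. Thus $K(t)$ is a kernel for each $t$.

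**Lemma 1.2.** *We have $I\le g/2t$. Consequently $\Sigma(M)\le 2V(t)$ for as long as the flow exists.*

*Proof.* For finitely supported $c:\Gamma\to\mathbb R$, put $w=\sum c_\gamma K_\gamma$ and $z=\sum c_\gamma^2K_\gamma$. Along the Ricci flow,
$$(\partial_t-\Delta)\left(2t|\nabla w|^2+w^2-z\right)=-4t|\nabla^2w|^2\le0 .$$
Initially $w^2\le z$, so the maximum principle gives $2t|\nabla w|^2\le z$.

Fix a point, a time and a unit vector $v$. Take $c_\gamma=d\log K_\gamma(v)$ for $\gamma$ in a finite set, and $c_\gamma=0$ otherwise. At that point $dw(v)=z$, so $z\le1/2t$. Exhausting $\Gamma$ gives $I(v,v)\le1/2t$.

Set $E_0:=(n-1)/2$. Writing $\operatorname{avg}$ for the average over $M$ with respect to $dv$, we have
$$\int\left(\frac{E}{(n-1)^2}\right)^{n/2}dv=V(t)\,\operatorname{avg}\left(\frac{tE}{E_0}\right)^{n/2}. \tag{1.2}$$
Since $tE\le n/2$, the average is at most $(n/(n-1))^{n/2}\le2$. ∎

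To remove the factor $2$, we must show that $tE$ rarely exceeds $E_0$. Let $u>0$ solve the conjugate heat equation $\partial_tu=-\Delta u+Ru$, with $\int u\,dv=1$, on an interval starting at $t_1>0$. As in [P1, §1], pull everything back by the flow of $\nabla\log u$. The measure $m=u\,dv$ then becomes independent of time. The lifted diffeomorphisms commute with $\Gamma$, so $K$ remains a kernel. Put
$$h:=g/t,\qquad s:=\log(t/t_1),\qquad m=e^{-f}dv_h,\qquad L:=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle .$$
Until the end of Proposition 1.4, geometric quantities refer to $h$, and a prime denotes $d/ds$. The equations become
$$\partial_sh=-2S,\qquad\partial_sK=LK,\qquad S:=Rc+\nabla^2f+\tfrac12h . \tag{1.3}$$
Moreover $I\le h/2$ and $R\ge-n/2$.

Define
$$N:=-\int f\,dm,\qquad G:=\int\left(R+\frac n2+|\nabla f|^2\right)dm .$$
Since $\partial_sf=-\operatorname{tr}S$, we have $N'=G\ge\int|\nabla f|^2dm$. Up to an additive constant, the expander entropy is $\mathcal W_+=N+G$. Its monotonicity formula [FIN, Theorem 1.1] reads
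$$\mathcal W_+'=2\int|S|^2\,dm. \tag{1.4}$$
We measure the failure of $K$ to be harmonic by
$$A:=\int Kp^2\,dm,\qquad p:=\frac{LK}{K}.$$

**Theorem 1.3 (Monotonicity).** *Under (1.3),*
$$\frac{d}{ds}\left(\mathcal W_+-A\right)\ge\frac2nA^2 .$$

*Proof.* Because $m$ is fixed, $z:=LK=Kp$ satisfies
$$\partial_sz=Lz+2\operatorname{div}_m(S\nabla K).$$
Differentiate $A=\int(z^2/K)\,dm$, integrate by parts, and use $\nabla z=K\nabla p+p\nabla K$. This gives
$$A'=\int\left(2p\,\partial_sz-p^2LK\right)dm=-2\int K|\nabla p|^2dm-4\int K\,S(\nabla p,q)\,dm. \tag{1.5}$$
By (1.1) and $I\le h/2$, we have $\int K|Sq|^2dm\le\frac12\int|S|^2dm$. Hence, by (1.4),
$$A'\le-\int K|\nabla p|^2dm+4\int K|Sq|^2dm\le-\int K|\nabla p|^2dm+\mathcal W_+' .$$
On the other hand,
$$A=\int p\,LK\,dm=-\int K\langle\nabla p,q\rangle\,dm. \tag{1.6}$$
Since $\int Ky\,dm=\int E\,dm\le n/2$, Cauchy–Schwarz gives $A^2\le\frac n2\int K|\nabla p|^2dm$. ∎

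*Remark.* The error term is exactly the derivative of $\mathcal W_+$, so we need no separate control of $Rc$ or $\nabla^2f$. When $S=0$, the theorem is a quantitative form of the zero–two law for the heat semigroup.

Next we compute the evolution of $y$. Put $\mathcal D:=\partial_s-L-2\langle q,\nabla\,\cdot\,\rangle$ and $Q:=\nabla^2\log K$. Integration by parts gives $(\int K\phi\,dm)'=\int K\,\mathcal D\phi\,dm$. From $\partial_s\log K=L\log K+y$ and the Bochner formula,
$$\mathcal Dy=2\left(S-Rc-\nabla^2f\right)(q,q)-2|Q|^2. \tag{1.7}$$
For convex $\psi$, therefore,
$$\frac d{ds}\int K\psi(y)\,dm\le\int K\psi'(y)\,\mathcal Dy\,dm. \tag{1.8}$$

We have $\operatorname{tr}Q=\beta-y$, where $\beta:=p+\langle\nabla f,q\rangle$. Let $c:=Q(\nu,\nu)$, where $\nu$ is a unit vector parallel to $q$. Restricting $Q$ to $\nu^\perp$ gives
$$(n-1)|Q|^2\ge(y+c-\beta)^2. \tag{1.9}$$
Finally, $2yc=\langle q,\nabla y\rangle$, so
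$$\int K\psi'(y)\,2yc\,dm=\int\langle\nabla K,\nabla\psi(y)\rangle\,dm=-\int Kp\,\psi(y)\,dm. \tag{1.10}$$

These formulae give the sharp estimate on any long interval where little scaled volume is lost.

**Proposition 1.4.** *For each $\varepsilon>0$ there are $\delta,\Lambda>0$, depending only on $n$ and $\varepsilon$, with the following property. Suppose the flow exists on $[0,e^{\Lambda+1}t_1]$ and $V(e^{\Lambda+1}t_1)\ge e^{-\delta}V(t_1)$. Then at time $t=e^\Lambda t_1$,*
$$\operatorname{avg}\left(t\operatorname{tr}_gI-E_0\right)_+\le\varepsilon .$$

*Proof.* Following [FIN, §1], choose $u$ to be constant in space at the final time $s=\Lambda+1$. Write $\tilde V(s)=\operatorname{vol}(h(s))$, which is a constant multiple of $V$.

By Jensen's inequality $N\ge-\log\tilde V$, with equality at $s=\Lambda+1$. So the total increase of $N$ is at most $\delta$:
$$\int_0^{\Lambda+1}G\,ds\le\delta. \tag{1.11}$$
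Likewise $N(\Lambda)+\log\tilde V(\Lambda)\le\delta$. The left side is the relative entropy of $m$ with respect to $dv_h/\tilde V$, so Pinsker's inequality gives
$$\left\|m-dv_h/\tilde V\right\|_{L^1}\le\sqrt{2\delta}\qquad\text{at }s=\Lambda. \tag{1.12}$$

By (1.11), $G\le\delta$ at some time in $[\Lambda,\Lambda+1]$. Since $G(0)\ge0$, the nondecreasing function $B(s):=\mathcal W_+(s)-\mathcal W_+(0)$ lies between $0$ and $2\delta$ on $[0,\Lambda]$. Theorem 1.3 gives $(A-B)'\le-\frac2n(A-B)_+^2$, and hence
$$A(s)\le\frac n{2s}+2\delta,\qquad0<s\le\Lambda. \tag{1.13}$$

Put $a:=E_0+\varepsilon/4$. Choose a smooth convex function $\psi$ that vanishes on $[0,a]$ and satisfies $0\le\psi'\le1$ and $\psi(y)\ge y-E_0-\varepsilon/2$. Note that $\psi\le y\psi'$. Set
$$J:=\int K\psi(y)\,dm\le\frac n2 .$$
Fix $\theta\in(E_0/a,1)$ and define $b>0$ by $2b=\theta-E_0/a$. By (1.9),
$$2E_0|Q|^2\ge\theta(y+c)^2-\frac{\beta^2}{1-\theta}\ge\theta\left(y^2+2yc\right)-\frac{\beta^2}{1-\theta}.$$
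Under (1.3), equation (1.7) says $\mathcal Dy=y-2|Q|^2$. So (1.8) and (1.10) give
$$E_0J'\le\int K\left[\psi'y\,(E_0-\theta y)+\theta p\,\psi+\frac{\beta^2}{1-\theta}\right]dm .$$

Where $\psi'\ne0$ we have $y\ge a$, and so $E_0-\theta y\le-2by$. We also have
$$|p|\psi\le b\,\psi'y^2+\frac{p^2}{4b},\qquad\psi'y^2\ge E_0\psi .$$
By (1.1) and $I\le h/2$, we have $\int K\beta^2dm\le2A+G$. Altogether,
$$J'\le-bJ+C(A+G),\qquad C=C(n,\varepsilon).$$
Integrating over $[\Lambda/2,\Lambda]$ and using (1.11) and (1.13), we get
$$J(\Lambda)\le\frac n2e^{-b\Lambda/2}+\frac Cb\left(\frac n\Lambda+2\delta\right)+C\delta .$$
This is at most $\varepsilon/4$ when $\Lambda$ is large and $\delta$ is small.

Jensen's inequality on each fibre now gives
$$\int(E-E_0)_+\,dm\le\frac\varepsilon2+J\le\frac{3\varepsilon}4\qquad\text{at }s=\Lambda .$$
Since $(E-E_0)_+\le1/2$, the claim follows from (1.12) after decreasing $\delta$. ∎

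*Proof of Theorem 1.1.* We return to the metric $g$. Take $\delta,\Lambda$ from Proposition 1.4, choose an integer $k\ge1/\delta$, and put $T=e^{k(\Lambda+1)}$. Divide $[t_0,Tt_0]$ into $k$ intervals of the form $[t_1,e^{\Lambda+1}t_1]$.

If $\log V$ drops by more than $\delta$ on each of them, then $V(Tt_0)\le V(t_0)/e$. Lemma 1.2 then gives $\Sigma(M)\le V(t_0)$.

Otherwise Proposition 1.4 applies on one of the intervals. Since $tE\le n/2$, we have $(tE/E_0)^{n/2}\le1+C_n(tE-E_0)_+$. By (1.2), $\Sigma(M)\le(1+C_n\varepsilon)V(t_0)$, and it remains to rename $\varepsilon$. ∎

*A static version.* For a single metric $g$, let $\rho\ge0$ be the negative part of the smallest eigenvalue of $Rc$.

**Theorem 1.5.** *If $n\ge4$, every metric on $M$ satisfies*
$$\Sigma(M)\le\int\left(\frac{\rho}{n-1}\right)^{n/2}dv .$$

*Proof.* Solve the heat equation for the fixed metric $h=g$. The derivations of (1.5)–(1.10) used only $\partial_sh=-2S$, $\partial_sK=LK$ and the constancy of $m$. So these formulae hold with $S=0$, $f=0$, $m=dv$ and $\beta=p$.

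Here $\mathcal Dp=0$, so $p$ is bounded uniformly in time. By (1.7),
$$\mathcal Dy\le2\rho y-\tfrac2n(y-p)^2,$$
so $y$ is also uniformly bounded. Then (1.5) and (1.6) give $A'\le-A^2/C$, and $A\to0$.

Take $\psi=y^k$ with $k=n/2-1\ge1$, approximating it by smooth convex functions if necessary. By (1.9), $(n-1)|Q|^2\ge y^2+2yc-2yp$. Hence (1.7), (1.8) and (1.10) give
$$\frac d{ds}\int Ky^k\,dv\le-\frac{2k}{n-1}\int K\left(y^{n/2}-(n-1)\rho\,y^{n/2-1}\right)dv+C\sqrt A .$$
The integral on the left is nonnegative, so its derivative is at least $-o(1)$ along some sequence $s_j\to\infty$. Hölder's inequality then yields
$$\limsup_j\int Ky^{n/2}dv\le(n-1)^{n/2}\int\rho^{n/2}dv .$$
Finally, $\int E^{n/2}dv\le\int Ky^{n/2}dv$ by Jensen's inequality. ∎

## §2 Hyperbolic volume and four-manifolds

In this section $(X,g_X)$ is a closed oriented hyperbolic $n$-manifold. We first recall why $\Sigma(M)$ is bounded below. We include the arguments because their details are needed later.

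**Proposition 2.1.** (a) *$\|M\|\le c_n\Sigma(M)$, where $c_n=\sqrt{n!}\,(n-1)^nn^{-n/2}$.*

(b) *If $\phi:M\to X$ has degree $d$, then $|d|\operatorname{vol}X\le\Sigma(M)$.*

*Proof.* (a) By Gromov's duality and mapping theorems [G1], $\|M\|$ is the supremum of $\langle c,[M]\rangle$ over invariant alternating cocycles $c:\Gamma^{n+1}\to[-1,1]$. The pairing is computed by labelling the vertices of a lifted triangulation equivariantly with elements of $\Gamma$. Consider the form
$$\omega=\sum c(\gamma_0,\dots,\gamma_n)\,K_{\gamma_0}\,dK_{\gamma_1}\wedge\dots\wedge dK_{\gamma_n},$$
which descends to $M$.

If we interpolate linearly between two equivariant partitions of unity, the cocycle identity shows that the corresponding form on $M\times[0,1]$ is closed. So $\int\omega$ does not depend on the partition. Using the partition given by barycentric coordinates, we find $\int\omega=\langle c,[M]\rangle$.

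Put $q_\gamma=\nabla\log K_\gamma$. By Cauchy–Schwarz and the Cauchy–Binet formula,
$$|\omega|\le\sum K_{\gamma_1}\cdots K_{\gamma_n}\left|\det(q_{\gamma_1},\dots,q_{\gamma_n})\right|\le\sqrt{n!\det I}\le\sqrt{n!}\,(E/n)^{n/2}.$$

(b) Let $\Gamma$ act on $\mathbb H^n$ through $\phi_*$, and fix $o\in\mathbb H^n$. Let $\nu_\gamma$ be the visual probability measure on $\partial\mathbb H^n$ seen from $\gamma o$, and put $\mu_x=\sum K_\gamma(x)\nu_\gamma$. With $b_\xi$ the Busemann functions, the barycenter $F(x)$ is the unique zero of $\int db_\xi\,d\mu_x(\xi)$ [BCG2]. The map $F$ is smooth and equivariant, so it descends to a map $M\to X$ homotopic to $\phi$.

Let $H=\int db_\xi\otimes db_\xi\,d\mu_x$, evaluated at $F(x)$. It is positive definite with trace $1$. Differentiating the defining equation of $F$ gives
$$\langle(1-H)\,dF(v),w\rangle=-\sum_\gamma dK_\gamma(v)\int db_\xi(w)\,d\nu_\gamma .$$
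By Cauchy–Schwarz,
$$\left|H^{-1/2}(1-H)\,dF(v)\right|^2\le I(v,v). \tag{2.1}$$
By [BCG2, Appendix B], for $n\ge3$ the function $\sqrt{\det H}/\det(1-H)$ is at most $n^{n/2}(n-1)^{-n}$. Moreover, it is close to this value only when $H$ is close to $1/n$. Therefore
$$|\operatorname{Jac}F|\le\frac{\sqrt{\det H}}{\det(1-H)}\sqrt{\det I}\le\frac{n^{n/2}}{(n-1)^n}\sqrt{\det I}\le\left(\frac E{(n-1)^2}\right)^{n/2}. \tag{2.2}$$
Now integrate over $M$. ∎

**Corollary 2.2.** *Let $\phi:M\to X$ have degree $d$.*

(a) *Every immortal Ricci flow on $M$ has $V_\infty\ge|d|\operatorname{vol}X$.*

(b) *For each $\varepsilon>0$ there is $T'=T'(n,\varepsilon)$ such that, if $R(g_0)\ge-n(n-1)$ and the flow from $g_0$ exists on $[0,T']$, then*
$$(1+\varepsilon)\operatorname{vol}(g_0)\ge|d|\operatorname{vol}X .$$
*If the flow is immortal, then $\operatorname{vol}(g_0)\ge|d|\operatorname{vol}X$.*

(c) *If $n\ge4$, every metric on $M$ satisfies $\int\rho^{n/2}dv\ge(n-1)^{n/2}|d|\operatorname{vol}X$.*

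*Proof.* Parts (a) and (c) follow from Proposition 2.1(b) together with Theorems 1.1 and 1.5. In (b), the maximum principle gives $R\ge-n(n-1)/(1+2(n-1)t)$. Hence
$$V(t_0)\le\left(1+\frac1{2(n-1)t_0}\right)^{n/2}\operatorname{vol}(g_0).$$
Choose $t_0$ large and apply Theorem 1.1. ∎

*Remark.* All three bounds are attained by hyperbolic metrics. By (b), a counterexample to Schoen's conjecture must become singular by a time that depends only on $n$ and its volume ratio. By (c), the hyperbolic metric on $X$ minimizes $\int(\max|\sec|)^{n/2}dv$, where the maximum is taken at each point.

We turn to equality in (a). The argument follows the pattern of the equality case in [BCG2]. Put $\hat g(t):=g(t)/2(n-1)t$.

**Theorem 2.3 (Rigidity).** *Let $\phi:M\to X$ have degree $d\ne0$. Let $g(t)$ be an immortal flow with $|Rm|\le C/t$ and $V_\infty=|d|\operatorname{vol}X$. Then for large $t$ there are covering maps $F_t:M\to X$, homotopic to $\phi$, such that $F_t^*g_X-\hat g(t)\to0$ in $C^k(\hat g(t))$ for every $k$.*

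*Proof.* Let $F_t$ be the barycenter map of $K(t)$. We compute with $\hat g(t)$, which has bounded curvature and volume $V(t)$.

Since $V_\infty>0$, Proposition 1.4 applies on all sufficiently late intervals. Hence $(E-(n-1)^2)_+\to0$ in $L^1$, and $E$ is bounded by Lemma 1.2. On the other hand, $\int|\operatorname{Jac}F_t|\,dv\ge V_\infty$. So every term of (2.2) tends to $1$ in $L^1$. It follows that, in measure,
$$H\to\frac1n,\qquad I-\frac{(n-1)^2}n\,\hat g\to0 .$$
By (2.1), the singular values of $dF_t$ are at most $1+o(1)$ in measure, while their product tends to $1$. Thus the function
$$D:=\min\left\{\tfrac14,\ |H-1/n|+|F_t^*g_X-\hat g|\right\}$$
tends to zero in $L^1$.

We claim that $D$ is uniformly Lipschitz. If $|c_\gamma|\le1$, then $\sum c_\gamma K_\gamma$ is a solution of the heat equation bounded by $1$. The Bernstein–Shi estimates on $[t/2,t]$ bound all its derivatives with respect to $\hat g(t)$, and they require no injectivity radius bound. So $x\mapsto\mu_x$ has uniformly bounded derivatives in the total variation norm. Where $D<1/4$ we have $H\le3/4$. There the implicit function theorem bounds all derivatives of $F_t$ and of $H$. This proves the claim.

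Let $t_j\to\infty$. By the Bishop–Gromov inequality and Fubini's theorem, for each $r$,
$$\int_M\Big(\operatorname*{avg}_{B(x,r)}D\Big)\,dv(x)\le C(r)\int_MD\,dv\to0 .$$
The total volume is bounded below. So there are points $x_j$ such that the average of $D$ over $B(x_j,r)$ tends to zero for every $r$. By the Lipschitz bound and Bishop–Gromov again, $D\to0$ uniformly on each of these balls.

For large $j$, then, $F_{t_j}$ is a local diffeomorphism on $B(x_j,r)$ that changes lengths by a factor of at most $2$. Let $x\in B(x_j,r-1)$. By lifting paths, we see that the image of $B(x,1)$ contains a ball of radius $1/4$ in $X$. Hence $\operatorname{vol}B(x,1)\ge v_0$, with $v_0>0$ depending only on $X$.

The total volume is also bounded above, so $M=B(x_j,r)$ for some fixed $r$ and all large $j$. Thus $D\to0$ uniformly on $M$, and $F_{t_j}$ is a covering map. Interpolation with the derivative bounds gives convergence in $C^k$. The sequence $t_j$ was arbitrary, so the theorem follows. ∎

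We now specialize to dimension four and prove the conjecture of [FZZ].

**Theorem 2.4 (Gromov–Hitchin–Thorpe inequality).** *Let $n=4$ and $\|M\|>0$. Suppose that a solution of the volume-normalized Ricci flow on $M$ exists for all time with uniformly bounded scalar curvature. Then the unnormalized flow is immortal, and*
$$2\chi(M)-3|\tau(M)|\ \ge\ \frac{3}{2\pi^2}V_\infty\ \ge\ \frac{3}{2\pi^2}\Sigma(M)\ \ge\ \frac1{17\pi^2}\|M\| .$$
*The same inequalities hold on any $M^4$ for any immortal unnormalized flow with $R\le C/t$.*

*Proof.* Let $\bar t$ be the time variable of the unit-volume flow, and let $g(t)$ be the unnormalized flow. Lemma 1.2 and Proposition 2.1(a) give
$$\frac{dt}{d\bar t}=\operatorname{vol}(g(t))^{1/2}\ge ct$$
for some $c>0$. Hence $g(t)$ is immortal and $R\le C/t$. It therefore suffices to prove the last assertion.

The first inequality is obtained as in [FZZ]. Work with $\tilde g=g/t$ and $s=\log t$, and put $Z=Rc+\tilde g/2$ and $r=\operatorname{tr}Z$. Then $r$ is nonnegative and bounded, and
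$$\partial_s\,dv=-r\,dv,\qquad\partial_sr=\Delta r+2|Z|^2-r .$$
The first equation gives $\int^\infty\!\int r\,dv\,ds<\infty$. Together the two equations give
$$\frac d{ds}\int r\,dv=\int\left(2|Z|^2-r-r^2\right)dv .$$
Since $r$ and $\int r\,dv$ are bounded, $\int^\infty\!\int|Z|^2dv\,ds<\infty$.

Along some sequence of times, therefore, the traceless Ricci tensor $Rc^\circ$ tends to zero in $L^2$, and $\int R^2dv\to4\lim\operatorname{vol}(\tilde g)=144V_\infty$. The Gauss–Bonnet and signature formulae give
$$2\chi\pm3\tau=\frac1{4\pi^2}\int\left(2|W^\pm|^2+\frac{R^2}{24}-\frac{|Rc^\circ|^2}2\right)dv .$$
Passing to the limit proves the first inequality. The second is Theorem 1.1. The third follows from Proposition 2.1(a), since $3/(2c_4)=\sqrt{24}/81>1/17$. ∎

Recall that a solution of the normalized flow is *non-singular* if it exists for all time with uniformly bounded curvature [H].

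**Corollary 2.5.** *Let $M^4$ be homotopy equivalent to a closed oriented hyperbolic four-manifold $X$. Suppose $M$ carries a non-singular solution, or an immortal flow with $|Rm|\le C/t$. Then $M$ is diffeomorphic to $X$. After rescaling and up to diffeomorphisms, the flow converges smoothly to the hyperbolic metric.*

*Proof.* We have $\Sigma(M)\ge\operatorname{vol}X>0$. As in the preceding proof, a non-singular solution therefore gives an immortal flow with $|Rm|\le C/t$. Since $\tau(M)=0$ and $2\chi(M)=\frac3{2\pi^2}\operatorname{vol}X$, Theorem 2.4 gives $V_\infty\le\operatorname{vol}X$. By Corollary 2.2(a), equality holds. Now apply Theorem 2.3 with $|d|=1$. ∎

Applied to an Einstein metric, this recovers the uniqueness theorem of [BCG2] for Einstein metrics on hyperbolic four-manifolds.

The sharp constant also gives new obstructions. If $M^4$ maps to $X$ with degree $d\neq0$ and carries a flow as in Theorem 2.4, then
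$$2\chi(M)-3|\tau(M)|\ge2|d|\chi(X).$$
For $M=X\#\mathbb{CP}^2$ the left side equals $2\chi(X)-1$. So this manifold carries no such flow, although it satisfies the strict Hitchin–Thorpe inequality.

Theorem 1.1 uses the flow only through the lower bound on $R$, the estimate $I\le g/2t$, and the entropy formula. A continuation through singularities that retained these three properties, together with the degree of the barycenter map, would be a natural route to Schoen's conjecture in full. We have not constructed one.
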